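\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Def}[Th]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Dp}{\Delta_\pi}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{$\cO_\infty$ Excluded for Poincar\'e Covariant Sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
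\maketitle

\begin{abstract}
We consider Haag dual nets with the Bisognano--Wichmann property in three or more spacetime dimensions and prove that every irreducible, Poincar\'e covariant DHR sector of positive energy has finite statistics. No mass gap, particle structure or phase space condition is assumed.
\end{abstract}

\section{Introduction}

In the theory of Doplicher and Roberts \cite{DR}, a localized morphism $\varrho$ of finite statistical dimension $d$ is induced by field operators $\Psi_1,\dots,\Psi_d$,
\begin{equation}\label{CUNTZ}
\Psi_j^*\Psi_k=\delta_{jk}1,\qquad \varrho(A)=\sum_j\Psi_jA\Psi_j^*,
\end{equation}
which generate the Cuntz algebra $\cO_d$. These formulas also make sense for $d=\infty$. Binnenhei \cite{CB} showed that $\cO_\infty$ arises from every implementable Bogoliubov endomorphism of the Weyl algebra which is not an automorphism. Such endomorphisms are reducible. Whether $\cO_\infty$ can go with an \emph{irreducible} sector is the problem of infinite statistics, left open by Doplicher, Haag and Roberts \cite{DHR}.

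Infinite statistics is impossible for sectors of massive particles \cite{F1,BF}, but it occurs for covariant sectors of chiral theories \cite{F2,Ca}. The general question in four dimensions is discussed in \cite{Ca,Do}. Here we answer it for Poincar\'e covariant sectors of nets with the Bisognano--Wichmann property: \emph{in three or more spacetime dimensions, every irreducible covariant sector of positive energy has finite statistics} (Theorem~\ref{th:MAIN}). The closest earlier work is that of Longo \cite{L1} and of Bertozzini, Conti and Longo \cite{BCL}. They attach to a covariant sector a weight $\psi$ on a wedge algebra, whose total mass is the statistical dimension when that is finite. This weight is recalled in Sect.~\ref{sec:BAS}, and our task is to show that it is bounded.

In Sect.~\ref{sec:NULL} we decompose the null momenta of the sector along the edge of the wedge. In the vacuum sector this decomposition is due to Casini, Test\'e and Torroba \cite{CTT} (see \cite{MTW} for free fields); we prove the version we need. Sect.~\ref{sec:CONE} bounds these momenta on vectors of the natural cone. It is guided by the link between entropy and purifications of least null energy \cite{CF,HL}.

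Irreducibility and Lorentz covariance are combined in Sect.~\ref{sec:FAR}. Since boosts can be undone approximately by local observables, a suitable state is a superposition of strongly boosted copies of one vector, moving in all directions. This limits the growth of the $\psi$--size of its support in distant wedges. Two ideas lie behind this step: Kesten's random walks \cite{Ke}, and the conflict between infrared clouds and Lorentz symmetry \cite{Bu}. In Sect.~\ref{sec:FIN} the two kinds of estimates produce a translation invariant vector in the product of the sector with its conjugate, and such a vector exists only if $\psi$ is bounded.

\section{Basic Notions}\label{sec:BAS}

Points of Minkowski space, of dimension at least three, are written as $x=\alpha\ell_++\beta\ell_-+ye_y+x''$, where $\ell_\pm=(\pm1,1,0,\dots)$, $e_y=(0,0,1,0,\dots)$, and $x''$ collects any further coordinates. A pair $(a,b)$ stands for $a\ell_++b\ell_-$. The wedge $W=\{\alpha>0,\ \beta>0\}$ has causal complement $W'=-W$. The boosts $\Lambda(t)$ and the reflection $j$ act by
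$$\Lambda(t)(\alpha,\beta)=(e^{-2\pi t}\alpha,e^{2\pi t}\beta),\qquad j(\alpha,\beta)=(-\alpha,-\beta)$$
and fix the other coordinates. We put $O_r=\{|x^0|+|\vec x|<r\}$. For a self--adjoint $G$, the symbol $[G>\gamma]$ denotes a spectral projection, and $\omega_\zeta$ is the functional of a vector $\zeta$.

Let $O\mapsto\cA(O)$ be an irreducible local net of von Neumann algebras over the double cones, on a separable Hilbert space $\cH$. The algebra of a wedge is the von Neumann algebra generated by the double cones in it, and $\cM\equiv\cA(W)$. We assume:
\begin{itemize}
\item[(i)] Haag duality holds for double cones.
\item[(ii)] The net is covariant under a positive energy representation $U$ of the proper orthochronous Poincar\'e group. The invariant unit vector $\Omega$ is unique up to a phase and cyclic for each $\cA(O)$.
\item[(iii)] The modular objects of $(\cM,\Omega)$ satisfy $\Delta^{it}=U(\Lambda(t))$, $J\cA(O)J=\cA(jO)$ and $JU(g)J=U(jgj)$.
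\end{itemize}
Condition (iii) is the Bisognano--Wichmann property \cite{BW,GL}. It gives $\cM'=\cA(W')$. Moreover $\cM$ is a factor, because boost invariant vectors are translation invariant. We write $\omega=\omega_\Omega$.

Let $\pi$ be an irreducible representation on $\cH_\pi$ satisfying the DHR selection criterion. We assume that it is covariant under a positive energy representation $U_\pi$ of the covering of the Poincar\'e group. We write $U_\pi(x)=e^{iP\cdot x}$ and $P_\pm=\pm P\cdot\ell_\pm\geq0$.

A bounded operator $R:\cH\to\cH_\pi$ \emph{intertwines} an algebra if $RA=\pi(A)R$ for all its elements. For a double cone or wedge $Z$, the \emph{fields} $R\in\cF(Z)$ are the operators which intertwine all $\cA(O)$ with $O\subset Z'$. Each $\cF(Z)$ contains unitaries. The formula $\pi(A)=RAR^*$, with $R\in\cF(O)$ unitary and $O$ spacelike to a given wedge, extends $\pi$ normally to the algebra of that wedge. If the complements of two wedges meet, one $O$ serves for both, so the two extensions agree where both are defined. Similarly, they agree with $\pi$ on local elements. For wedges we set $\cB(Z)=\pi(\cA(Z'))'$.

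We identify $\cH_\pi$ with $\cH$ by a unitary in $\cF(O_*)$, with $O_*\subset W$. Then $\pi$ becomes a localized morphism $\varrho$, and $\cF(W)=\cB(W)=\cM$. The cocycle $z(g)=U_\pi(g)U(g)^*$ takes local values. Let $\Dp^{it}=U_\pi(\Lambda(t))$. By \cite{L1} and \cite[Sect.~5]{BCL} there is a normal semifinite faithful weight $\psi$ on $\cB(W)$ with $(D\psi:D\omega)_t=z(\Lambda(t))$. Its spatial derivative with respect to $\omega|_{\cM'}$ is $\Dp$, so that
\begin{equation}\label{PSI}
\psi(RR^*)=\nm{\Dp^{1/2}R\Omega}^2,\qquad R\in\cF(W),
\end{equation}
and $\iota(X)=J\Dp^{1/2}X^*\Omega$ is its GNS map in the standard form of $\cM$. Furthermore $\psi=\omega\circ\Phi$, where $\varrho\circ\Phi$ is a normal semifinite faithful operator valued weight from $\cB(W)$ to $\pi(\cM)$. Covariance provides $\psi_Z$ and $\Phi_Z$ for all wedges $Z$. For $W'$ one replaces $\Dp$ by $\Dp^{-1}$.

We say that $T(s)=e^{isG}$ is \emph{scaled by} a nonsingular positive operator $\Delta_0$ if $\Delta_0^{it}T(s)\Delta_0^{-it}=T(e^{-2\pi t}s)$. The following facts will be used.

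\begin{Lem}[{\cite[Prop.~2.4]{BCL}}]\label{lem:AXB}
Let $T(s)=e^{isG}$ be scaled by $\Delta_0$. Then $G\geq0$ if and only if $T(s)$ maps $\dom\Delta_0^{1/2}$ into itself for one, and then for all, $s>0$. In this case one has, on that domain and for $s\geq0$,
$$\Delta_0^{1/2}T(s)=T(-s)\Delta_0^{1/2},\qquad \Delta_0^{1/4}T(s)=e^{-sG}\Delta_0^{1/4}.$$
\end{Lem}

\emph{Borchers' theorem} \cite{Bo,L2}. If $G\geq0$ and $T(s)\cK\subset\cK$ for a standard real subspace $\cK$ and all $s\geq0$, then $T$ is scaled by $\Delta_\cK$, and $J_\cK T(s)J_\cK=T(-s)$.

\emph{Wiesbrock's theorem} \cite{Wi,AZ,L2}. If $\cK_1\subset\cK$ are standard and $\Delta_\cK^{-it}\cK_1\subset\cK_1$ for $t\geq0$, then $T(1-e^{-2\pi t})=\Delta_{\cK_1}^{it}\Delta_\cK^{-it}$ extends to such a group, with $T(1)\cK=\cK_1$. For a half--sided modular inclusion of von Neumann algebras, $\Ad T(1)$ maps the larger algebra onto the smaller one.

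\emph{The Borchers--Arveson theorem} (see \cite[Sect.~4.2]{BGN}). If a flow on a von Neumann algebra $\cN$ is implemented by $e^{isG}$ with $G\geq0$, then it has a unique minimal positive generator $G_0$ affiliated with $\cN$. For every $G$ as above, $G-G_0$ is positive and affiliated with $\cN'$.

Each statement about $\ell_+$ has a mirror image for $\ell_-$, obtained by exchanging $\alpha$ and $\beta$ and reversing the signs of $t$ and of the generators. We use these without comment. For instance, \eqref{PSI} and Lemma~\ref{lem:AXB} give
\begin{equation}\label{MON}
\psi(X)=\psi_{W+x}(X)\quad\text{if }x\in\overline W,\ X\in\cB(W+x)_+,\ \psi_{W+x}(X)<\infty.
\end{equation}

Call $R\in\cF(W)$ \emph{regular} if $\Dp^{1/2}R\Omega=R^\sharp\Omega$ for some $R^\sharp\in\cF(W')$. Regularity for other wedges is defined by covariance. In particular $R^\sharp$ is regular for $W'$, with $R^{\sharp\sharp}=R$.

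\begin{Lem}\label{lem:REG}
{\rm(a)} If $R\in\cF(W)$ is regular and $A,B\in\cM$, then $\pi(A)RB$ is regular, and $(\pi(A)RB)^\sharp=\pi(JB^*J)R^\sharp JA^*J$.

{\rm(b)} If $\Phi(RR^*)$ is bounded, then $R$ is regular and $\nm{R^\sharp}^2\leq\nm{\Phi(RR^*)}$. The vectors $R\Omega$ with $R$ regular form a core for $\Dp^{1/2}$.

{\rm(c)} If $R$ is regular for $W'$ and $A\in\cM'$, then $\omega_{RA\Omega}\leq\nm A^2\nm{R^\sharp}^2\psi$ on $\cB(W)$.
\end{Lem}
\begin{proof}
Since $\iota$ is a module map, $\Dp^{1/2}RB\Omega=\pi(JB^*J)\Dp^{1/2}R\Omega$. The same rule for $W'$, applied to $R^\sharp$, gives $\Dp^{1/2}\pi(A)R\Omega=R^\sharp JA^*J\Omega$. This proves (a).

For (b), take the last equation as the definition of $R^\sharp$. The squared norm of its left side is $\omega(A\Phi(RR^*)A^*)$, which gives the bound. Replacing $A$ by $BA$, with $B$ entire for the modular group, shows that $R^\sharp$ intertwines $\cM$. The vectors in question are dense because $\Phi$ is semifinite. They form a core because their set is $\Dp^{it}$--invariant.

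For (c), let $R_1\in\cF(W)$ with $\psi(R_1R_1^*)<\infty$, and let $B\in\cM'$. Then
$$\ip{B\Omega}{R_1^*RA\Omega}=\ip{\Dp^{1/2}R_1\Omega}{\Dp^{-1/2}\pi(B^*)RA\Omega}.$$
By (a) for $W'$, the last vector has norm at most $\nm A\nm{R^\sharp}\nm{B\Omega}$. Every positive element of $\cB(W)$ has the form $R_1R_1^*$.
\end{proof}

\section{Implementability of Null Deformations}\label{sec:NULL}

A \emph{cut} is a continuous piecewise linear function $f(y)$ with finitely many kinks. We think of it as the surface $\alpha=f(y)$ in the null plane $\beta=0$. The null rotations
$$n_\nu(\alpha,\beta,y)=(\alpha-\nu y-\nu^2\beta,\ \beta,\ y+2\nu\beta)$$
preserve this plane. For an affine cut $l(y)=c-\nu y$, let $U_l=U(c\ell_+)U(n_\nu)$. Then $\cM_l\equiv U_l\cM U_l^*$ is the algebra of the wedge
\begin{equation}\label{WL}
W_l=\{\beta>0,\ \alpha+\nu y-\nu^2\beta>c\}.
\end{equation}

\begin{Lem}\label{lem:VAC}
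The map $l\mapsto U_l$ extends to a unitary representation $f\mapsto U_f$ of the additive group of cuts which fixes $\Omega$ and is covariant under translations of $y$. The groups $s\mapsto U_{sf}$ are continuous and scaled by $\Delta$, and $JU_fJ=U_{-f}$. The algebras $\cM_f\equiv U_f\cM U_f^*$ decrease as $f$ increases. For convex $F$ and concave $G$,
\begin{equation}\label{CONV}
\cM_F=\bigcap_{l\leq F}\cM_l,\qquad \cM_G=\bigvee_{l\geq G}\cM_l\qquad(l\text{ affine}).
\end{equation}
\end{Lem}
\begin{proof}
For convex $F$ define $\cM_F$ by \eqref{CONV}. It contains a local algebra, and $U_l\cM_FU_l^*=\cM_{F+l}$. If $F\geq0$, then $\cM_F\subset\cM$ is half--sided modular. Wiesbrock's theorem yields a group $T_F$ with $\Ad T_F(s)(\cM)=\cM_{sF}$ for $s>0$.

Suppose that $T,T',T''$ fix $\Omega$, are scaled by $\Delta$, and satisfy $\Ad(T(a)T'(a))(\cM)=\Ad T''(a)(\cM)$ for all $a>0$. Equating the modular groups of the two sides gives
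$$T(a)T'(s)T(-a)=T''(s)T(-s),\qquad a>\max(s,0).$$
The right side does not depend on $a$, so $T$ and $T'$ commute.

Let $k_b=(y-b)_+$. Both $k_b+1$ and $k_b-(y-b)$ are convex and nonnegative, so this observation shows that $T_{k_b}$ commutes with all $U_l$. Hence, for convex $F$ and $s>0$,
$$\Ad T_{k_b}(s)(\cM_F)=\bigcap_{l\leq F,\ l'\leq sk_b}\cM_{l+l'}=\cM_{F+sk_b},$$
because an affine minorant of a sum of convex cuts is a sum of affine minorants. Using the observation again, we see that the groups $T_{k_b}$ commute with each other. For $f=l+\sum c_ik_{b_i}$ put $U_f=U_l\prod T_{k_{b_i}}(c_i)$. This is consistent with the definition of $\cM_F$.

If $f\geq f'$, write $f-f'=F-F'$ with convex $F\geq F'$. Applying $\Ad U_{f'-F'}$ to $\cM_F\subset\cM_{F'}$ gives $\cM_f\subset\cM_{f'}$. Finally $JU_fJ=U_{-f}$ by (iii) and Borchers' theorem. Thus $\cM_{-f}=J\cM_f'J$, which gives the second formula in \eqref{CONV}.
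\end{proof}

If $f$ is bounded, $\cM_f$ and $\cM_f'$ lie in wedge algebras, so $\pi$ is defined on both. Their images commute. To see this, write $f=F+G$ with $F$ convex and $G$ concave. By \eqref{CONV}, $\cM_f$ is generated by the $\cM_{F+l}$ with $l\geq G$, and $\cM_f'$ by the $\cM_{G+l'}'$ with $l'\leq F$. These lie in $\cA(W_{l+l'})$ and $\cA(W_{l+l'}')$, respectively.

\begin{Def}
A \emph{lift} of a bounded cut $f\geq0$ is a self--adjoint $G\geq0$ on $\cH_\pi$ such that $T(s)=e^{isG}$ is scaled by $\Dp$ and
$$T(s)\pi(A)T(-s)=\pi(U_{sf}AU_{-sf})$$
for all $A$ in $\cA(W+c\ell_+)$ or $\cA(W'+c\ell_+)$, $c\in\RR$.
\end{Def}

For example, $P_+$ is a lift of $1$. By Lemma~\ref{lem:AXB}, if $R$ is regular for $W$ and $s\geq0$, then so is $T(s)RU_{-sf}$, and
\begin{equation}\label{FLOW}
\bigl(T(s)RU_{-sf}\bigr)^\sharp=T(-s)R^\sharp U_{sf}.
\end{equation}
The same holds for $W'$ and $s\leq0$.

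\begin{Prop}\label{prop:LIFT}
Every bounded cut $f\geq0$ has a lift $P_f$ with the following properties. The $P_f$ commute with each other, with $P_+$ and with $U_\pi(n_\nu)$, and they are covariant under translations of $y$. If $f\leq f'$, then $P_{f'}-P_f$ is a lift of $f'-f$. If $f\leq1$, then $P_+-P_f$ is a lift of $1-f$.
\end{Prop}
\begin{proof}
Let $\cR_f$ be the space of regular $R\in\cF(W)$ such that $R$ intertwines $\cM_f'$ and $R^\sharp$ intertwines $\cM_{-f}$. It decreases as $f$ increases, and by Lemma~\ref{lem:REG}(a) it is a bimodule over $\cM_f$. By \eqref{FLOW} it contains the translates of all regular fields by $c\ell_+$, for $c\geq\sup f$. So the closure $t_f$ of $\Dp^{1/2}$ restricted to $\cR_f\Omega$ is injective, with dense domain and range.

Let $\Delta_f$, $J_f$ be the modular objects of $(\cM_f,\Omega)$. Put $\sigma_t=\Ad\Delta_f^{it}$ and $v=JJ_f=U_{-2f}$. For entire $A\in\cM_f$ we have $JA^*J\Omega=v\sigma_{-i/2}(A)v^*\Omega$. For entire $A\in\cM_f'$ we have $\pi(A)R\Omega=RB\Omega$, where $B=J_f\sigma_{-i/2}(A)^*J_f\in\cM_f$. In both cases Lemma~\ref{lem:REG}(a) gives
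$$t_f\,\pi(A)\supset\pi\bigl(v\sigma_{-i/2}(A)v^*\bigr)\,t_f.$$
Combining this with its adjoint, we get $t_f^*t_f\,\pi(A)\supset\pi(\sigma_{-i}(A))\,t_f^*t_f$. Between vectors of compact spectral support for $\log t_f^*t_f$, the function $z\mapsto(t_f^*t_f)^{iz}\pi(\sigma_{-z}(A))(t_f^*t_f)^{-iz}$ is therefore entire, bounded and periodic, hence constant. So $(t_f^*t_f)^{it}$ implements $\sigma_t$ on $\pi(\cM_f)$ and on $\pi(\cM_f')$.

The real subspace $\cK_f=\{\zeta\oplus\overline{t_f\zeta}\}$ of $\cH_\pi\oplus\overline{\cH_\pi}$ is standard. Its modular operator is diagonal, with first entry $t_f^*t_f$. The inclusion $\cK_f\subset\cK_0$ is half--sided modular, since $\Lambda(-t)$ multiplies cuts by $e^{2\pi t}$. Wiesbrock's theorem gives a group $T(s)=e^{isG}$ on $\cH_\pi$, scaled by $\Dp$, with $G\geq0$ and
\begin{equation}\label{DOM}
T(1-e^{-2\pi t})=(t_f^*t_f)^{it}\Dp^{-it},\qquad T(1)\dom\Dp^{1/2}=\dom t_f.
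\end{equation}
By Borchers' theorem for $\cK_f$, it commutes with $U_\pi(c\ell_+)$. Since $\Delta_f^{it}\Delta^{-it}=U_{(1-e^{-2\pi t})f}$, the operator $T(s)$ with $s<1$ implements $\Ad U_{sf}$ on $\pi(\cM_{(1-s)f})$ and $\pi(\cM_{(1-s)f}')$. These contain the images of a translate of $\cM$ and of $\cM'$. Translating along $\ell_+$, we see that $G$ is a lift of $f$.

Let $\cN$ be the von Neumann algebra generated by all $\pi(\cA(O))$ with $\overline O$ disjoint from the plane $\beta=0$. Let $P_f$ be the Borchers--Arveson generator of $\Ad T(s)$ on $\cN$. By its uniqueness, $P_f$ is scaled by $\Dp$, so it is a lift. For the same reason it has the asserted commutation and covariance properties, which hold for the flows by Lemma~\ref{lem:VAC}.

By \eqref{FLOW} and Lemma~\ref{lem:REG}(b), $e^{iP_f}$ maps $\dom\Dp^{1/2}$ into $\dom t_f$. Then \eqref{DOM} and Lemma~\ref{lem:AXB} give $P_f-G\geq0$, so $P_f=G$. If $f\leq f'$, then $\dom t_{f'}\subset\dom t_f$. If $f\leq1$, then $U_\pi(\ell_+)\dom\Dp^{1/2}\subset\dom t_f$. The remaining assertions now follow from \eqref{DOM} and Lemma~\ref{lem:AXB}.
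\end{proof}

\section{On the Natural Cone of the Wedge Algebra}\label{sec:CONE}

For $\eta\in\cH$, let $\xi(\eta)$ be the vector in the natural cone of $\cM$ which induces $\omega_\eta$ on $\cM$. Recall that $\nm{\xi(\eta)-\xi(\eta')}^2\leq\nm{(\omega_\eta-\omega_{\eta'})|_\cM}$ \cite[Ch.~IX]{T}.

Let $G$ be a lift of $f$. Put $T(s)=e^{isG}$, $\theta_s=\Ad T(s)$ and $z_s=T(s)U_{-sf}$. For $s\geq0$ we have $z_s\in\cM$ and $\theta_s(\cM)\subset\cM$. If $\psi(X^*X)<\infty$, Lemma~\ref{lem:AXB} gives $\iota(U_{sf}XT(-s))=JT(-s)J\iota(X)$. Hence
\begin{equation}\label{HAT}
\iota(\theta_s(X))=\hat T(s)\iota(X),\qquad \hat T(s)\equiv z_sJT(-s)J,\qquad s\geq0.
\end{equation}
These unitaries extend to a group $\hat T(s)=e^{is\hat G}$ which implements $\theta_s$ on $\cM$ for $s\geq0$. It is scaled by the modular operator of $\psi$, and for $s\geq0$ it commutes with the Tomita operator. By Lemma~\ref{lem:AXB}, $\hat G\geq0$ and $J\hat T(s)J=\hat T(-s)$. By \eqref{HAT}, the map $G\mapsto\hat G$ respects commutativity and sums of commuting lifts.

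The operators $\hat P_\pm$ are the null momenta of the product of $\varrho$ with its conjugate. Indeed, the formula
$$V(g)=\varrho\bigl(Jz(jgj)J\bigr)\,U_\pi(g)$$
defines a continuous representation of the covering of the Poincar\'e group. For $x\in\overline W$, the operator $Jz(jx)J$ lies in $\cA(W'+x)$, on which the translate of $\varrho$ by $x$ is trivial. So $V(x)=z(x)JU_\pi(jx)J$. As in \eqref{HAT}, it follows that $V(x)\iota(X)=\iota(U_\pi(x)XU_\pi(-x))$ when $x$ is a positive multiple of $\ell_\pm$ or any multiple of $e_y$. The translation spectrum of $V$ is Lorentz invariant and $\hat P_+\geq0$, so it lies in the forward cone. In particular, the generator $\hat P_y$ of $V(ye_y)$ satisfies
\begin{equation}\label{SPEC}
\hat P_y^2\leq\hat P_+\hat P_-.
\end{equation}

The next lemma is a Beurling--Deny inequality, of the kind known for noncommutative Dirichlet forms \cite{Ci}.

\begin{Lem}\label{lem:KATO}
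Let $G$ be a lift, let $G'$ be either $G$ or $\hat G$, and let $s\geq0$. Then
$$\ip{\xi(\eta)}{(1-e^{-s\hat G})\xi(\eta)}\leq2\ip\eta{(1-e^{-sG'})\eta},\qquad\eta\in\cH.$$
\end{Lem}
\begin{proof}
On $M_2(\cM)$ consider the weight $\chi=\psi\oplus\omega$ and the endomorphisms $\Theta_s=\Ad(T(s)\oplus U_{sf})$ if $G'=G$. If $G'=\hat G$, take $\chi=\psi\oplus\psi$ and $\Theta_s=\Ad(T(s)\oplus T(s))$. The standard form is $M_2(\cH)$. The GNS implementation of $\Theta_s$ acts entrywise, with generators $\hat G$, $G'$, $JG'J$ in the entries $11$, $12$, $21$. As above, its generator $\mathbf G$ is positive, and Lemma~\ref{lem:AXB} gives
$$e^{-s\mathbf G}\Delta_\chi^{1/4}\iota_\chi(XX^*)=\Delta_\chi^{1/4}\iota_\chi\bigl(\Theta_s(X)\Theta_s(X)^*\bigr)$$
for $X$ in the left Hilbert algebra of $\chi$. So $e^{-s\mathbf G}$ preserves the natural cone.

Let $\eta=v\xi'$ be the polar decomposition, with $v\in\cM$ and $\xi'$ in the cone of $\cM$. Then $\xi(\eta)=vJvJ\xi'$. The two vectors
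$$\Xi_\pm=\begin{pmatrix}\xi(\eta)&\pm\eta\\ \pm J\eta&\xi'\end{pmatrix}$$
lie in the cone of $M_2(\cM)$, because they arise from $0\oplus\xi'$ by conjugation with $ve_{12}\pm e_{22}$. Thus $\ip{\Xi_+}{e^{-s\mathbf G}\Xi_-}\geq0$. The entry $22$ contributes at most $\nm\eta^2$, and the claim follows.
\end{proof}

We now bound $\hat G$ in terms of $\psi$. The resolvent argument follows Petz and Carlen--Vershynina \cite{CV}. Here and below, $C$ denotes constants which may change from line to line.

\begin{Lem}\label{lem:ENT}
Let $G$ be a lift, $\eta$ a unit vector, $s_0>0$, $m\geq2$ and $0<\varepsilon\leq1$. Suppose that
\begin{itemize}
\item[\rm(a)] $\nm{\eta-X\eta}\leq\varepsilon$ for some $X\in\cM$ with $\psi(XX^*)\leq e^m$;
\item[\rm(b)] $\nm{T(s_0)\eta-\zeta}\leq\varepsilon$ for some $\zeta$ with $\omega_\zeta\leq e^m\psi$ on $\cM$.
\end{itemize}
Then $\nm{[\hat G>m^5/s_0]\,\xi(\eta)}\leq C(\varepsilon^{1/2}+m^{-1/2})$, with an absolute constant $C$.
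\end{Lem}
\begin{proof}
For $-s_0\leq s\leq0$ let $\xi_s=\xi(T(-s)\eta)$. Let $\Delta_s$ be the relative modular operator of $\psi$ and $\xi_s$, a nonsingular operator on $\overline{\cM\xi_s}$. For $\lambda>0$ put
$$k(s,\lambda)=\ip{\xi_s}{\lambda\Delta_s(1+\lambda\Delta_s)^{-1}\xi_s},\qquad y_{s,\lambda}=J\Delta_s^{1/2}(1+\lambda\Delta_s)^{-1}\xi_s.$$
Completing the square gives
\begin{equation}\label{SQ}
\nm{(1-X)\xi_s}^2+\lambda\psi(XX^*)\geq k(s,\lambda)+\lambda\nm{\iota(X^*)-y_{s,\lambda}}^2
\end{equation}
whenever $\psi(XX^*)<\infty$, and the infimum of the left side is $k(s,\lambda)$. If $s'=s+\sigma\geq s$, then $\nm{(1-X)\xi_{s'}}=\nm{(1-\theta_\sigma(X))\xi_s}$. Insert into \eqref{SQ} the image under $\theta_\sigma$ of a minimizing sequence for $s'$. By \eqref{HAT},
\begin{equation}\label{INC}
\lambda\nm{y_{s,\lambda}-\hat T(\sigma)y_{s',\lambda}}^2\leq k(s',\lambda)-k(s,\lambda).
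\end{equation}
In particular $k$ increases with $s$.

By (a), $k(0,e^{-2m})\leq\varepsilon^2+e^{-m}$. By (b), $\nm{X^*\zeta}^2\leq e^m\psi(XX^*)$ for all $X$. Pairing $(1-X)T(s_0)\eta$ with $\zeta$ then gives $k(-s_0,e^{2m})\geq1-C(\varepsilon+e^{-m/2})$. So for every $s$, the spectral measure of $\Delta_s$ in $\xi_s$ has mass at most $C(\varepsilon+e^{-m/2})$ outside $[e^{-2m},e^{2m}]$. Since $J\xi_s=\xi_s$ and $\int_\RR(e^va)^{1/2}(1+e^va)^{-1}dv=\pi$ for $a>0$, we obtain
\begin{equation}\label{REC}
\Bigl\lVert\xi_s-\frac1\pi\int_{-3m}^{3m}e^{v/2}y_{s,e^v}\,dv\Bigr\rVert\leq C(\varepsilon^{1/2}+e^{-m/4}).
\end{equation}

The increasing function $s\mapsto\int_{-3m}^{3m}k(s,e^v)\,dv$ takes values in $[0,6m]$. So it grows by at most $6m^{-3}$ on some interval $[s,s+\sigma_0]$ with $\sigma_0=s_0/\lceil m^4\rceil$. By \eqref{INC}, \eqref{REC} and the Schwarz inequality,
$$\nm{\xi_s-\hat T(\sigma)\xi_{s+\sigma}}\leq\varepsilon'\equiv C(\varepsilon^{1/2}+m^{-1}),\qquad0\leq\sigma\leq\sigma_0.$$
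Applying $J$ gives the same bound with $\hat T(-\sigma)$ in place of $\hat T(\sigma)$. Hence $\nm{\hat T(2\sigma)\xi_s-\xi_s}\leq2\varepsilon'$. Averaging the square over $\sigma$ yields $\nm{[\hat G>1/\sigma_0]\xi_s}\leq C\varepsilon'$. The vector $\hat T(s)\xi_s$ obeys the same bound and induces $\omega_\eta$ on $\cM$. Apply Lemma~\ref{lem:KATO} to it, with $G'=\hat G$ and time $s_0/m^5$.
\end{proof}

\section{Approximation in Distant Wedges}\label{sec:FAR}

For a field $R$, let $\nm R_1$ be the sum of $\nm R$ and the Lipschitz constant of $g\mapsto U_\pi(g)RU(g)^*$ at the identity. We use the same notation for observables. Smearing over the Poincar\'e group makes this norm finite. The aim of this section is the following result.

\begin{Prop}\label{prop:FAR}
For each $0<\delta<1$ there is a unit vector $w\in\cH_\pi$ such that, for all large $r$:
\begin{itemize}
\item[\rm(a)] there is $R_r\in\cF(O_r)$ with $\nm{R_r}_1\leq r^2$ and $\nm{w-R_r\Omega}\leq C(\log r)^{-1/2}$;
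\item[\rm(b)] for each of the two wedges $Z=\pm(W+(r,r))$ there is a contraction $X\in\cB(Z)$ with $\psi_Z(XX^*)\leq\exp(r^\delta)$ and $\nm{w-Xw}\leq C(\log r)^{-1/4}$.
\end{itemize}
\end{Prop}

We begin with a filter which predicts signals of low positive frequency.

\begin{Lem}\label{lem:FIL}
Let $L\geq2$, $S>0$ and $|s|\leq S$. There is a complex measure $\nu$ on $[s-2S/L,s+2S/L]$, of total variation at most $\exp(CL^4)$, such that $\hat\nu(q)=\int e^{iqt}d\nu(t)$ satisfies
$$|\hat\nu(q)|\leq1+C/L\quad(q\geq0),\qquad|\hat\nu(q)-1|\leq C/L\quad(0\leq q\leq L/S).$$
\end{Lem}
\begin{proof}
Let $a=SL^{-5}$ and
$$Y(q)=\frac{\sin^2(aq)}{aq}=\frac12\int_0^2\sin(aqt)\,dt.$$
This is the Fourier transform of a measure of total variation $1$ on $[-2a,2a]$, and $0\leq Y(q)\leq1$ for $q\geq0$. The function $\exp(-i(s/a)\min(Y,L^{-4}))$ on $[0,1]$ has Lipschitz constant at most $L^3$ in the variable $\phi$ defined by $Y=\sin^2(\phi/2)$. By Jackson's theorem it is within $C/L$ of a polynomial $\Pi(Y)$ of degree at most $L^4$. As $\Pi$ is bounded on $[0,1]$, the moduli of its coefficients sum to at most $\exp(CL^4)$. Put $\hat\nu(q)=e^{iqs}\Pi(Y(q))$. For $0\leq q\leq L/S$ we have $Y(q)\leq L^{-4}$ and $|(s/a)Y(q)-sq|\leq L^{-7}$.
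\end{proof}

Fix a field $R\in\cF(W)$. For $x=(a,b)$ and $m\in\RR$ define
$$h_x=\int_{\alpha>a,\ \beta>b}U_\pi(z)RR^*U_\pi(-z)\,\frac{dz}{(1+|z|)^4},\qquad D(x,m)=(1+e^mh_x)^{-1},$$
where $z=(\alpha,\beta,y)\in\RR^3$. Both operators lie in $\cB(W+x)$. The contraction $D(x,m)$ increases with $a$ and $b$, decreases with $m$, and satisfies
\begin{equation}\label{KF}
\ip\zeta{D(x,m)\zeta}=\min_{\zeta'}\bigl(\nm{\zeta-\zeta'}^2+e^{-m}\nm{h_x^{-1/2}\zeta'}^2\bigr).
\end{equation}
In expressions like $h_{x+z}$ the $y$--component of $z$ is ignored. Then
\begin{equation}\label{COV}
(1+|z|)^{-4}h_{x+z}\leq U_\pi(z)h_xU_\pi(-z)\leq(1+|z|)^4h_{x+z}.
\end{equation}

Let $n_\phi$ denote the null vector $(1,\cos\phi,\sin\phi,0,\dots)$. Its $(\alpha,\beta)$--components are $\frac12(\cos\phi+1,\cos\phi-1)$.

\begin{Lem}\label{lem:PRED}
Let $n=n_\phi$, $G=P\cdot n$, $S\geq1$, $L\geq2+\log S$ and $|s|\leq S$.

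{\rm(a)} Put $x'=x+sn-(2S/L,2S/L)$. For unit vectors $\zeta$,
$$\ip\zeta{D(x',m+CL^4)\zeta}^{1/2}\leq\ip\zeta{D(x,m)\zeta}^{1/2}+C/L+C\nm{[G>L/S]\zeta}.$$

{\rm(b)} Let $\bar D(x)$ be the average of $D(x_1,m_1)$ over $x_1\in x+[0,SL^{-1/2}]^2$ and $m_1\in[m,m+L^5]$. If $\nm\zeta\leq1$ and $\nm{G\zeta}\leq L^{1/2}/S$, then
$$\nm{(\bar D(x+sn)-\bar D(x))\zeta}\leq CL^{-1/2}.$$
The constants do not depend on $R$, $x$ or $m$.
\end{Lem}
\begin{proof}
(a) Let $\zeta'$ be the minimizer in \eqref{KF}, and put $\zeta''=\hat\nu(G)\zeta'=\int U_\pi(tn)\zeta'\,d\nu(t)$. On the support of $\nu$ we have $x'\leq x+tn$ in both components. So \eqref{COV} gives $\nm{h_{x'}^{-1/2}\zeta''}\leq\exp(CL^4)\nm{h_x^{-1/2}\zeta'}$. Since $G\geq0$,
$$\nm{\zeta-\zeta''}\leq\nm{(1-\hat\nu(G))\zeta}+(1+C/L)\nm{\zeta-\zeta'}.$$
Now use $\zeta''$ as a trial vector in \eqref{KF}.

(b) A shift of $x$ by $z$ changes $\bar D(x)$ by at most $C|z|L^{1/2}/S$ in norm. A shift of $m$ by $m'$ changes it by at most $2|m'|L^{-5}$. Put $K=\bar D(x+sn)-\bar D(x)$ and $p=[G\leq L/S]$. Averaging (a), once for $s$ and once for $-s$, gives $\nm{pKp}\leq CL^{-1/2}$. By \eqref{COV},
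$$\nm{[U_\pi(z),K]}\leq C\bigl(|z|L^{1/2}/S+L^{-5}\log(1+|z|)\bigr).$$
Let $\chi=\chi_0(SG/L)$, where $\chi_0$ is a fixed smooth function supported in $(-1,1)$, with $0\leq\chi_0\leq1=\chi_0(0)$. Fourier inversion gives $\nm{[\chi,K]}\leq CL^{-1/2}$. Hence $\nm{K\chi^2}\leq CL^{-1/2}$. Also $\nm{\zeta-\chi^2\zeta}\leq CL^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:FAR}]
Put $\gamma=\delta/6$. We first construct $w$.

Let $b_\phi$ be the boost of rapidity $\tau$ in the spatial direction of $n_\phi$. Let $g$ be a product of $k$ such boosts, with independent uniformly distributed angles. If $e_0$ is the unit time vector, then $ge_0$ has a rapidity $|g|$ and a uniformly distributed direction $\phi(g)$. Integrating over one angle at a time, we find
$$\mathbb E\,e^{-|g|/2}\leq\mathbb E\,(\ell_+\cdot ge_0)^{-1/2}=\Bigl(\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{(\cosh\tau-\sinh\tau\cos\phi)^{1/2}}\Bigr)^k.$$
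The expression in brackets is at most $C(1+\tau)e^{-\tau/2}$. So we can fix $\tau\geq1$ such that
\begin{equation}\label{FAST}
\mathbb P\bigl(|g|\leq(1-\gamma/8)k\tau\bigr)\leq e^{-k}\qquad\text{for all }k.
\end{equation}
Let $\delta_1=\frac14\min(1,\tau\gamma/8)$. Fix $0<\varepsilon\leq\gamma/8$ so small that $\sum_{i\leq\varepsilon N}\binom Ni2^i\leq e^{\delta_1N}$ for all $N$.

Choose a unit vector $\Psi=R_0\Omega$, where $R_0$ is a field localized in a double cone and $\nm{R_0}_1<\infty$. Since $\pi$ is irreducible, Kaplansky's theorem and smearing give local contractions $A_\phi$ with $\nm{A_\phi}_1<\infty$ and
$$\nm{\pi(A_\phi)U_\pi(b_\phi)\Psi-\Psi}<\varepsilon/2.$$
By compactness we may take $\phi\mapsto A_\phi$ piecewise constant. Let $O_{r_0}$ contain the localization regions of $R_0$ and all $A_\phi$. Put
$$Q=\frac1{2\pi}\int_0^{2\pi}\pi(A_\phi)U_\pi(b_\phi)\,d\phi,\qquad\mu=Q^*Q.$$
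Then $0\leq\mu\leq1$ and $\ip\Psi{\mu\Psi}>1-\varepsilon$. So there is a multiple $F$ of $t\mapsto(t-1+\varepsilon)_+$ for which $w\equiv F(\mu)\Psi$ is a unit vector.

Let $w_N$ be obtained by replacing $F$ with its $N$th Bernstein polynomial. Then
\begin{equation}\label{BERN}
\nm{w-w_N}\leq CN^{-1/2},\qquad w_N=\sum_{(1-\varepsilon)N\leq k\leq N}c_k\mu^k\Psi,\qquad\sum|c_k|\leq Ce^{\delta_1N}.
\end{equation}
Commuting the boosts to the right, we get
\begin{equation}\label{BEAM}
\mu^k\Psi=\mathbb E\,\pi(A)U_\pi(g)\Psi.
\end{equation}
Here $g$ is a product of $2k$ independent boosts as above. The random contraction $A$ is localized in the double cone of radius $r_0e^{2k\tau}$, and $\nm A_1\leq Cke^{2k\tau}$. Let $N(r)$ be the largest $N$ with $r_0e^{2N\tau}\leq r$. Then $w_{N(r)}$ has the form $R_r\Omega$ required in (a).

We prove (b) for $Z=W+(r,r)$. The other case is the same after a rotation by $\pi$. Let $r_1=r^{\delta/20}$. Translate $R_{r_1}$ by $(r_1,r_1)$ into $\cF(W)$, and average it over the boosts $\Lambda(t)$ with a Gaussian of width $r_1^{-4}$. This changes it by at most $C/r_1$ in norm. By \eqref{PSI}, the resulting field $R\in\cF(W)$ has
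\begin{equation}\label{SEED}
\psi(RR^*)\leq\exp(r_1^8).
\end{equation}
We use this $R$ to define $D$, and we put
$$d(S,m)=\ip w{D((4S,4S),m)w}.$$

Let $\zeta'$ be the average of $U_\pi(z)R\Omega$ over the ball of radius $r_1^{-3}$ around $-(r_1,r_1)$. Then $\nm{w-\zeta'}\leq C(\log r)^{-1/2}$. For $x=-(2r_1,2r_1)$ we have $\nm{h_x^{-1/2}\zeta'}^2\leq Cr_1^{13}$. So $\ip w{D(x,r_1)w}\leq C/\log r$ by \eqref{KF}. Apply Lemma~\ref{lem:PRED}(a) along $\ell_+$ and then along $\ell_-$, with $S=7r_1$ and $L=r_1^4$. Since $\nm{P^0R_{r_1}\Omega}\leq Cr_1^2$, this gives
\begin{equation}\label{START}
d(r_1,r_1^{17})\leq C/\log r.
\end{equation}

The main step is the following estimate, for large $S$ and all $m$:
\begin{equation}\label{STEP}
d(S^{1+\gamma/8},m+S^{5\gamma})\leq d(S,m)+C(\log S)^{-1/2}.
\end{equation}
To prove it, put $L=S^\gamma$ and $N=N(S)$. Call a vector $\pi(A)U_\pi(g)\Psi$ occurring in \eqref{BERN}, \eqref{BEAM} \emph{fast} if $|g|>(1-\gamma/8)2k\tau$. The null vector $g^{-1}n_{\phi(g)}$ has time component $e^{-|g|}$. So in the fast case
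$$\nm{(P\cdot n_{\phi(g)})U_\pi(g)\Psi}\leq Ce^{-|g|}\leq CS^{-1+\gamma/4}\leq L^{1/2}/S.$$
Moreover $A\in\cA(O_S)$, so $\pi(A)$ commutes with $\bar D(x)$ if both components of $x$ are at least $S$.

Let $\zeta,\zeta'$ be two fast vectors, with directions $n=n_\phi$ and $n'=n_{\phi'}$. Let $x=(a,a)$ with $a\geq3S$, and let $|s|\leq S$. Apply Lemma~\ref{lem:PRED}(b) first to $\zeta$ and then to $\zeta'$:
\begin{align*}
\ip{\zeta'}{\bar D(x+sn-sn')\zeta}&=\ip{\zeta'}{\bar D(x-sn')\zeta}+O(L^{-1/2})\\
&=\ip{\zeta'}{\bar D(x)\zeta}+O(L^{-1/2}).
\end{align*}
Both components of $n-n'$ equal $\frac12(\cos\phi-\cos\phi')$. If $|\cos\phi-\cos\phi'|\geq L^{-1/8}$, we can therefore move $a$ from $3S$ to $4SL^{1/8}$ in at most $8L^{1/4}$ steps. The operator
$$K=\bar D\bigl((4SL^{1/8},4SL^{1/8})\bigr)-\bar D\bigl((3S,3S)\bigr)$$
thus satisfies $|\ip{\zeta'}{K\zeta}|\leq CL^{-1/4}$.

For two independent random vectors, the condition on the angles fails with probability at most $CL^{-1/16}$. By \eqref{FAST}, one of them fails to be fast with probability at most $2e^{-N}$. Since $\nm K\leq1$,
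$$|\ip{w_N}{Kw_N}|\leq Ce^{2\delta_1N}(L^{-1/16}+e^{-N}).$$
By the choice of $\delta_1$, this is bounded by a negative power of $S$. Now \eqref{BERN} and the monotonicity of $D$ give \eqref{STEP}.

Starting from \eqref{START}, a number of applications of \eqref{STEP} depending only on $\delta$ leads to some $S\geq r$ and $m\leq r^\delta/2$ with $d(S,m)\leq C(\log r)^{-1/2}$. Put $x=(4S,4S)$ and $X=1-D(x,m)$. Then $\nm{w-Xw}^2\leq d(S,m)$ and $X^2\leq e^mh_x$. By \eqref{MON} and \eqref{SEED}, $\psi_Z(X^2)\leq C\exp(m+r_1^8)\leq\exp(r^\delta)$.
\end{proof}

\section{Finiteness of Statistics}\label{sec:FIN}

Put $\kappa=10^{-4}$, and let $w$ be given by Proposition~\ref{prop:FAR} for $\delta=\kappa/6$. For large $t$ let
$$x_t=(t,t^\kappa),\qquad\eta=U_\pi(-x_t)w,\qquad\xi_t=\xi(\eta).$$
For a lift $G$, on either of the two null planes bounding $W$, we write
$$G\prec p\quad\text{if}\quad\nm{[\hat G>p]\,\xi_t}\leq C(\log t)^{-1/8},$$
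with $C$ independent of $t$. If commuting lifts satisfy $G\prec p$ and $G'\prec p'$, then $G+G'\prec p+p'$.

Let $r=t^{\kappa/3}$, and let $\tilde R$ be the translate of $R_r$ by $-x_t$. It is localized in $\tilde O=O_r-x_t\subset W'$, and $\nm{\eta-\tilde R\Omega}\leq C(\log t)^{-1/2}$. The centre of $\tilde O$ has coordinate distance $a_+=t^\kappa$ from the plane $\beta=0$ and $a_-=t$ from the plane $\alpha=0$.

Given $u>0$, let $g_c$ be the cut which vanishes for $y\leq c$, equals $1$ for $y\geq c+u$ and is linear in between. Let $E_c^\pm$ be its lift from Proposition~\ref{prop:LIFT}, for the plane containing $\ell_\pm$. Then $E_u^\pm$ and $P_\pm-E_{-2u}^\pm$ are the parts of $P_\pm$ located at $y\geq u$ and at $y\leq-u$.

\begin{Lem}\label{lem:TAIL}
For $t^\kappa\leq u\leq t^{5/2}$,
$$E_u^\pm\prec4a_\pm t^{5\kappa}u^{-2},\qquad P_\pm-E_{-2u}^\pm\prec4a_\pm t^{5\kappa}u^{-2}.$$
\end{Lem}
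\begin{proof}
The four cases are alike, and we treat $G=E_u^+$, $f=g_u$. We check the hypotheses of Lemma~\ref{lem:ENT} with $s_0=u^2/4a_+\leq t^5$, $m=t^\kappa$ and $\varepsilon=C(\log t)^{-1/4}$. Hypothesis (a) follows from Proposition~\ref{prop:FAR}(b), at distance $t^5$, and \eqref{MON}.

For (b) we use the opposite wedge $Z=W'-x_t-(t^5,t^5)$. It carries a contraction $X\in\cB(Z)$ with $\psi_Z(XX^*)\leq M\equiv\exp(t^{5\delta})$ and $\nm{\eta-X\eta}\leq\varepsilon$. Let $p\in\cA(Z)$ be the spectral projection $[\Phi_Z(XX^*)\leq M^2]$. Then $\omega(1-p)\leq1/M$, and $\tilde R$ intertwines $\cA(Z)$. Therefore $\zeta_0\equiv\pi(p)X\tilde R\Omega$ is within $C\varepsilon$ of $\eta$.

Let $l(y)=s_0(1-y/u)$. Then $-s_0f\geq\min(0,l)$. By Lemma~\ref{lem:VAC}, $\cM_{-s_0f}$ lies in the algebra generated by the $\cM_{\vartheta l}$, $0\leq\vartheta\leq1$. On $\tilde O$ we have $\alpha<0$, $0<-\beta\leq2a_+$ and $|y|\leq u/4$, hence
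$$\alpha+\frac{\vartheta s_0}uy-\frac{\vartheta^2s_0^2}{u^2}\beta<\frac34\vartheta s_0.$$
By \eqref{WL}, $\tilde O$ is spacelike to all $W_{\vartheta l}$. The same is true of a double cone $O\subset Z$ on which $\alpha$ is sufficiently negative. Choose a unitary $R_1\in\cF(O)$. Then
$$\zeta_0=RA\Omega,\qquad R\equiv\pi(p)XR_1\in\cF(Z),\qquad A\equiv R_1^*\tilde R\in\cM_{-s_0f}'.$$
By Lemma~\ref{lem:REG}(b), $R$ is regular for $Z$ and $\nm{R^\sharp}\leq M$. Put
$$\zeta=T(s_0)\zeta_0=\bigl(T(s_0)RU_{-s_0f}\bigr)\bigl(U_{s_0f}AU_{-s_0f}\bigr)\Omega.$$
The second factor lies in $\cM'$. For the first, write $T(s_0)=e^{-is_0(P_+-G)}U_\pi(s_0\ell_+)$, and note that $Z+s_0\ell_+\subset W'$ and that $P_+-G$ is a lift. By \eqref{FLOW}, the first factor is regular for $W'$, with the same bound $M$. Lemma~\ref{lem:REG}(c) gives $\omega_\zeta\leq r^4M^2\psi\leq e^m\psi$.
\end{proof}

The next two lemmas use the transverse direction to pass from the tails to all of $P_\pm$.

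\begin{Lem}\label{lem:SPREAD}
$P_+\prec t^\kappa$ and $P_-\prec t^{-1/11}$.
\end{Lem}
\begin{proof}
The expectation values of $P_\pm$ in $\tilde R\Omega$ are at most $Cr^2$. So Lemma~\ref{lem:KATO} gives the first assertion.

For the second, take $u=t^{3/4}$ and consider the lifts $G_i=E^-_{3ui-2u}-E^-_{3ui+u}$, $0\leq i\leq t^{1/8}$. Their sum is at most $P_-$. So one of them has expectation value at most $Cr^2t^{-1/8}$ in $\tilde R\Omega$.

Consider the null rotation with parameter $\nu$ which fixes $\ell_-$ and the centre of $\tilde O$. It is the product of the corresponding null rotation about the origin, a translation along $\ell_-$, and the translation by $2\nu te_y$. By Proposition~\ref{prop:LIFT} it carries $G_0$ to $G_i$ for some $|\nu|\leq2t^{-1/8}$. It changes $\tilde R\Omega$ by at most $Cr^2t^{-1/8}$. Hence $\eta$ is within $C(\log t)^{-1/2}$ of a vector in which $G_0$ has expectation value at most $Cr^2t^{-1/8}$. Lemma~\ref{lem:KATO} gives $G_0\prec t^{-1/10}$. By Lemma~\ref{lem:TAIL} the same bound holds for $E_u^-$ and $P_--E_{-2u}^-$, and these three operators add up to $P_-$.
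\end{proof}

\begin{Lem}\label{lem:ITER}
$P_+\prec t^{-4}$ and $P_-\prec t^{-5/2}$.
\end{Lem}
\begin{proof}
Suppose that $P_\pm\prec p_\pm$, that $t^\kappa\leq u\leq t^{5/2}$ and that $u^2p_+p_-\leq t^{-\kappa}$. By \eqref{SPEC}, the translation $V(3ue_y)$ changes $\xi_t$ by at most $C(\log t)^{-1/8}$. It carries $\hat E_{-2u}^\pm$ to $\hat E_u^\pm$. So the bound of Lemma~\ref{lem:TAIL} for $E_u^\pm$ holds for $E_{-2u}^\pm$ as well. Adding the bound for $P_\pm-E_{-2u}^\pm$, we get
\begin{equation}\label{GAIN}
P_\pm\prec8a_\pm t^{5\kappa}u^{-2}.
\end{equation}

If $P_+\prec t^{-q}$ with $-\kappa\leq q\leq4$, take $p_-=t^{-1/11}$ and $u^2=t^{q+1/11-\kappa}$. Then \eqref{GAIN} gives $P_+\prec t^{-q-1/12}$. Starting from Lemma~\ref{lem:SPREAD}, we reach $P_+\prec t^{-4}$ in a fixed number of steps. Finally, apply \eqref{GAIN} to $P_-$ with $u=t^2$.
\end{proof}

\begin{Th}\label{th:MAIN}
Let $\cA$ be a net on Minkowski space of dimension at least three which satisfies {\rm(i)--(iii)}. Then every irreducible DHR representation of $\cA$ which is Poincar\'e covariant with positive energy has finite statistics.
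\end{Th}
\begin{proof}
Both components of $x=x_{t^2}-x_t$ lie in $[0,t^2]$. By Lemma~\ref{lem:ITER},
$$\nm{V(-x)\xi_t-\xi_t}\leq C(\log t)^{-1/8}.$$
The vectors $V(-x)\xi_t$ and $\xi_{t^2}$ induce the same state on $\cM$. Hence $\nm{\xi_{t^2}-\xi_t}\leq C(\log t)^{-1/16}$. Along $t=2^{2^k}$ these bounds are summable, so $\xi_t$ converges to a unit vector. By Lemma~\ref{lem:ITER} the limit is annihilated by $\hat P_\pm$. It therefore induces a normal state $\varphi$ on $\cB(W)$ which is invariant under $\Ad U_\pi((k,k))$, $k\geq0$.

Since $\psi$ is semifinite, there is $X\in\cB(W)_+$ with $\psi(X)<\infty$ and $\varphi(X)>0$. Let $X_k$ be its translate by $(k,k)$. Every weak limit point of the $X_k$ commutes with all local observables. It is thus a scalar, and by invariance of $\varphi$ it equals $\varphi(X)$. Lower semicontinuity and \eqref{MON} give
$$\varphi(X)\psi(1)\leq\liminf_k\psi(X_k)=\psi(X).$$
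So $d\equiv\psi(1)$ is finite. Since $\cM$ is a factor, $\Phi(1)=d$, and by rotation covariance $\Phi_{W'}(1)=d$.

The spatial derivatives of $\psi$ and $\psi_{W'}$ with respect to the vacuum are $\Dp$ and $\Dp^{-1}$. This says that the operator valued weights given by $\Phi$ and $\Phi_{W'}$ are dual to each other in the sense of \cite{Ko}. So $d^{-1}\varrho\circ\Phi$ is a conditional expectation of $\cM$ onto $\varrho(\cM)$ with index $d^2$. It follows that
$$\dim\bigl(\varrho^n(\cM)'\cap\cM\bigr)\leq d^{2n}.$$
This relative commutant contains the statistics operators, which represent the permutation group of $n$ objects. If the statistics were infinite, all irreducible representations of that group would occur \cite{DHR}. This would give $n!\leq d^{2n}$ for all $n$, which is impossible.
\end{proof}

\begin{Rem}
Lorentz covariance of the sector is used in an essential way in Proposition~\ref{prop:FAR}. The theorem makes no assertion about sectors which are only translation covariant, or about charges which are only localizable in spacelike cones.
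\end{Rem}

\begin{Cor}
Let $\varrho$ be an irreducible localized morphism as in Theorem~\ref{th:MAIN}. Suppose that it is implemented, as in \eqref{CUNTZ}, by a Hilbert space $H$ of isometries in a field algebra, and that its statistics operator is the flip of $H\otimes H$ up to a sign. Then $H$ is finite--dimensional, so the C*--algebra it generates is not $\cO_\infty$.
\end{Cor}
\begin{proof}
Otherwise every irreducible representation of the permutation group would occur in $H^{\otimes n}$, for all $n$, and the statistics would be infinite.
\end{proof}

\end{document}
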